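# Sharp boundary rigidity on bounded domains: a proof of the Burns–Krantz conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a bounded domain and $p$ a $C^2$ (or Dini-smooth) boundary point. We prove that a holomorphic self-map of $\Omega$ with $f(z)=z+o(|z-p|^3)$ is the identity. No convexity, pseudoconvexity or finite type condition is assumed. This proves the Burns–Krantz conjecture with the optimal exponent. For automorphisms, $o(|z-p|^2)$ suffices. We also find the optimal exponents under an interior cone condition. These results follow from a Harnack-type inequality for the displacement of a holomorphic self-map, valid on every complex manifold with an absolute constant.

## 1. Introduction

### The problem and previous results

How much does the jet of a holomorphic map at one boundary point determine? For strongly pseudoconvex domains this is well understood. The Julia–Wolff–Carathéodory theorem and [BZ] describe the possible jets. Bracci and Fornæss [BF] showed that a nondegenerate first jet forces the range to contain cones. Burns and Krantz [BK] proved that a self-map with $f(z)=z+o(|z-p|^3)$ is the identity.

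These results rest on comparison with the ball or on Lempert's theory of convex domains, and neither is available near a general weakly pseudoconvex point. The basic uniqueness question there is the following; see [Z, Conjecture 1.3].

**Conjecture (Burns–Krantz).** Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type and let $p\in\partial\Omega$. There is an $m$ such that every holomorphic self-map with $f(z)=z+o(|z-p|^m)$ is the identity.

To our knowledge, the best previous results are these.

* **Strongly pseudoconvex points.** Huang [H] obtained the exponent $3$ at such a point of any bounded domain. See [BZZ] for local versions.
* **Convex domains.** Huang [H] treated finite type, with an exponent depending on the type. Zimmer [Z] obtained the exponent $4$ for $C^2$ boundary. Recently Lou, Qiao, Wang and Zhong [LQWZ] obtained the exponent $3$ at Dini-smooth points of bounded convex domains, and the sharp range of exponents at convex corners.
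* **Special domains.** These include certain fibered domains [FR], the polydisc and symmetrized bidisc [Zw], and some nonsmooth complex ellipsoids [Ch].
* **Automorphisms.** Determination by some finite jet is known for real-analytic boundaries [BER, LM], and under a bounded geometry hypothesis on an invariant Kähler metric [Z]. Determination by $2$-jets is known in the strongly pseudoconvex case (Huang; see [R, §2]) and for real-analytic hypersurfaces of finite type in $\mathbb C^2$ [ELZ].
* **Maps with an interior fixed point.** On strongly pseudoconvex domains $o(|z-p|^2)$ suffices, by work of Huang [H] and Rong [R].

### New results

We show that these rigidity phenomena do not depend on the complex geometry of the boundary.

Say that $\Omega$ satisfies the *interior Dini condition* at $p\in\partial\Omega$ if
$$
\{z:\ 0<|z-p|<r_0,\ \operatorname{Re}\langle z-p,\nu\rangle>|z-p|\,\mu(|z-p|)\}\subset\Omega \tag{1}
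$$
for some $r_0>0$, some unit vector $\nu$, and some nondecreasing $\mu\ge0$ with $\int_0^{r_0}\mu(x)\,dx/x<\infty$. This holds at every $C^{1,\alpha}$ or Dini-smooth boundary point. It also holds whenever $\Omega$ contains a ball with $p$ on its boundary. Write
$$
\Gamma_\theta=\{z:\ \operatorname{Re}\langle z-p,\nu\rangle>|z-p|\cos\theta\}.
$$

**Theorem A.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain satisfying the interior Dini condition at $p$. Let $f:\Omega\to\Omega$ be holomorphic, and fix any $\theta\in(0,\pi/2)$. Each of the following conditions, as $z\to p$ in $\Gamma_\theta$, implies $f=\mathrm{id}$.*

*(a) $f(z)=z+o(|z-p|^3)$.*

*(b) $f$ is an automorphism and $f(z)=z+o(|z-p|^2)$.*

*(c) $f$ has a fixed point in $\Omega$ and $f(z)=z+o\big(|z-p|^2/\log(1/|z-p|)\big)$.*

Part (a) proves the conjecture with $m=3$. In (a) and (b), $o$ cannot be replaced by $O$. In (c) the power $2$ is optimal for $n\ge2$, but we do not know whether the logarithm can be removed.

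**Corollary.** *Let $\Omega,p,\theta$ be as in Theorem A. Let $F:\Omega\to\Omega'\subset\mathbb C^n$ be a biholomorphism whose differential has an invertible limit at $p$ within $\Gamma_\theta$. If $G:\Omega\to\Omega'$ is holomorphic and $G-F=o(|z-p|^3)$ in $\Gamma_\theta$, then $G=F$. If $G$ is biholomorphic, $o(|z-p|^2)$ suffices.*

Put $\delta(z)=\operatorname{dist}(z,\partial\Omega)$. *Nontangentially* means within each region $\{z\in\Omega:|z-p|<a\,\delta(z)\}$.

**Theorem B.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain and $p\in\partial\Omega$. Let $f:\Omega\to\Omega$ be holomorphic with $f(z)=z+o(|z-p|^m)$ nontangentially. Then $f=\mathrm{id}$ in each of the following cases.*

*(a) $\Omega$ contains $\Gamma_\theta\cap\{|z-p|<r_0\}$ for some $\nu$, some $r_0>0$ and some $\theta\in(0,\pi/2]$, and $m=1+\pi/\theta$. For automorphisms, $m=1+\pi/(2\theta)$ suffices.*

*(b) $\Omega$ is the unit ball of any complex norm, $p$ is any boundary point, and $m=3$. For automorphisms, $m=2$ suffices.*

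The exponents in (a) are optimal for every $n$ and $\theta$. In particular, boundary rigidity of finite order holds at every boundary point of every bounded Lipschitz domain.

The underlying estimate has an invariant form. Let $c_X$ and $k_X$ be the Carathéodory and Kobayashi pseudodistances, normalized by $k_{\mathbb D}(0,\zeta)=\operatorname{artanh}|\zeta|$. Let $\ell_X(z,w)$ be the Lempert function, that is, the infimum of $\operatorname{artanh}|\zeta|$ over holomorphic maps $\Phi:\mathbb D\to X$ with $\Phi(0)=z$ and $\Phi(\zeta)=w$.

**Theorem C.** *There is an absolute constant $C$ such that, for every connected complex manifold $X$, every holomorphic $f:X\to X$, and all $z,w$ with $\ell_X(z,w)<\infty$,*
$$
\tanh c_X(w,f(w))\le C\,e^{4\ell_X(z,w)}\sup_{k_X(z,x)<1}k_X(x,f(x)).
$$
*For automorphisms, $4$ can be replaced by $2$. Both exponents are optimal.*

Inequalities of this kind were proved for the disc by Christodoulou and Short [CS]. For bounded convex domains, [LQWZ] gives one in terms of the first jet of $f$ at $z$, with a constant depending on the dimension.

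### The method

For a bounded holomorphic function $g$, consider the Poisson average of its values along an orbit:
$$
u(t,x)=e^{-t}\sum_{j\ge0}\frac{t^j}{j!}\,g(f^j(x)).
$$
This function is entire in $t$ and bounded by $\sup|g|$ for $t\ge0$. Where $f$ is close to the identity, $u$ is also bounded on a large complex disc of times. The maximum principle transports this bound along analytic discs in $X$. Only the radius of the disc of times deteriorates, while the bound stays the same. Cauchy's estimate for $\partial_tu(0,x)=g(f(x))-g(x)$ then gives the result.

The tools have classical antecedents. Poisson averages are familiar from Borel summation and semigroup theory. Lemma 1 is a finite difference estimate of the kind used to approximate near-identity maps by flows; compare [N, GV]. Lemma 2 is an elementary case of the maximum principle associated with the cross theorem [JP]. For automorphisms we use sampling with a Gaussian multiplier, as in [SS]. We prove everything we need about these tools.

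## 2. Two lemmas

Let $X$ be a connected complex manifold and $f:X\to X$ a holomorphic map. On $H^\infty(X)$ with the supremum norm, put
$$
Tg=g\circ f,\qquad \Delta=T-I.
$$
Then $\|T\|\le1$ and $\|\Delta\|\le2$.

We work with an open ball $B(z,r)$ for a pseudodistance $d$, in either of two settings.

* **(E)** $X$ is a domain in $\mathbb C^n$, $d$ is the Euclidean distance, and the Euclidean ball $B(z,r)$ is contained in $X$.
* **(K)** $d=k_X$ and $0<r\le1$.

Theorems A and B use only (E). In Sections 2 and 3 we assume that $\varepsilon>0$ and
$$
d(x,f(x))\le\varepsilon\quad\text{for all }x\in B(z,r), \tag{2}
$$
and we set $R=r/(33\varepsilon)$.

**Lemma 1.** *If $\|g\|\le1$, then $|\Delta^mg|\le m!\,R^{-m}$ on $B(z,r/2)$ for every $m\ge0$.*

*Proof.* Suppose that $\eta>0$ and $d(x,z)+\eta\le r$, and that $h\in H^\infty(X)$ satisfies $|h|\le A$ on $B(x,\eta)$. We claim that
$$
|h(y)-h(x)|\le 6A\,d(x,y)/\eta\qquad\text{whenever }d(x,y)<\eta/2. \tag{3}
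$$

In case (E) this follows from the Schwarz lemma on the complex line through $x$ and $y$.

In case (K), take a chain $x=x_0,\dots,x_l=y$ and holomorphic discs $\phi_i$ with $\phi_i(0)=x_{i-1}$ and $\phi_i(a_i)=x_i$, where $a_i\ge0$ and $\sum\operatorname{artanh}a_i<\eta/2$. Each $\phi_i$ maps $\{|\zeta|<\tanh(\eta/2)\}$ into $B(x,\eta)$. Since $\tanh(\eta/2)\ge\eta/3$, the Schwarz lemma gives
$$
|h(x_i)-h(x_{i-1})|\le \frac{2Aa_i}{\tanh(\eta/2)}\le\frac{6A}{\eta}\operatorname{artanh}a_i .
$$
Summing and taking the infimum over chains proves (3).

Now fix $m\ge1$ and put $\eta=r/(2m)$. If $\varepsilon<\eta/2$, apply (3) successively to $h=\Delta^jg$ with $y=f(x)$. This gives
$$
|\Delta^jg|\le(6\varepsilon/\eta)^j\quad\text{on }B(z,r-j\eta),\qquad 0\le j\le m.
$$
If $\varepsilon\ge\eta/2$, the same bound follows from $\|\Delta\|\le2$. Take $j=m$ and use $m^m\le e^m m!$ and $12e<33$. On $B(z,r/2)$ we obtain
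$$
|\Delta^mg|\le(12m\varepsilon/r)^m\le m!\,R^{-m}.\qquad\square
$$

For $0<\rho\le1/3$ and $\zeta\in\mathbb D$, put
$$
\beta(\zeta)=\frac\pi4\cdot\frac{1-|\zeta|}{\log(1/\rho)}<\frac\pi4 .
$$
Recall that $\tanh$ maps the strip $|\operatorname{Im}\sigma|<\pi/4$ conformally onto $\mathbb D$, and maps $\mathbb R$ onto $(-1,1)$.

**Lemma 2.** *Let $v$ be bounded and holomorphic on $\mathbb D\times\mathbb D$. Suppose that $|v(s,\zeta)|\le M$ whenever $s$ is real or $|\zeta|\le\rho$. Then*
$$
|v(\tanh\sigma,\zeta)|\le M\qquad\text{for all }\zeta\in\mathbb D\text{ and }|\operatorname{Im}\sigma|<\beta(\zeta).
$$

*Proof.* We may assume $|\zeta|>\rho$. Since $\log(1/|\zeta|)\ge1-|\zeta|$, we can choose $\rho_1\in(|\zeta|,1)$ so close to $1$ that
$$
|\operatorname{Im}\sigma|<\frac\pi4\cdot\frac{\log(\rho_1/|\zeta|)}{b},\qquad\text{where } b=\log(\rho_1/\rho).
$$
Write $\zeta=\rho_1e^{i\lambda_0}$, so that $\operatorname{Im}\lambda_0=\log(\rho_1/|\zeta|)\in(0,b)$. Put
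$$
\kappa=\operatorname{Im}\sigma/\operatorname{Im}\lambda_0,\qquad a=\sigma-\kappa\lambda_0.
$$
Then $a$ and $\kappa$ are real, and $|\kappa|b<\pi/4$. Hence
$$
H(\lambda)=v\big(\tanh(a+\kappa\lambda),\,\rho_1e^{i\lambda}\big)
$$
is bounded and holomorphic near the closed strip $0\le\operatorname{Im}\lambda\le b$.

On the lower edge of the strip, the first argument of $v$ is real. On the upper edge, the second argument has modulus $\rho$. So $|H|\le M$ on both edges, and the three lines theorem gives $|v(\tanh\sigma,\zeta)|=|H(\lambda_0)|\le M$. $\square$

It is essential that the conclusion does not involve $\sup|v|$.

## 3. The displacement inequality

**Proposition 3.** *Assume (2), in setting (E) or (K). Let $0<\rho\le1/3$, and let $\Phi:\mathbb D\to X$ be holomorphic with $\Phi(\{|\zeta|\le\rho\})\subset B(z,r/2)$. Then, for $\|g\|\le1$, $\zeta\in\mathbb D$ and $w=\Phi(\zeta)$,*
$$
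|g(f(w))-g(w)|\le C_0\,\frac{\varepsilon}{r}\left(\frac{\log(1/\rho)}{1-|\zeta|}\right)^{q}. \tag{4}
$$
*Here $C_0$ is an absolute constant and $q=2$. If $f$ is an automorphism, one can take $q=1$.*

### Proof for self-maps

Define
$$
u(t,x)=(e^{t\Delta}g)(x)=\sum_{m\ge0}\frac{t^m}{m!}\Delta^mg(x).
$$
This function is holomorphic on $\mathbb C\times X$, and $|u(t,x)|\le e^{2|t|}$. Since $e^{t\Delta}=e^{-t}e^{tT}$ and $\|T\|\le1$,
$$
|u(t,x)|\le1\qquad\text{for }t\ge0,\ x\in X.
$$
By Lemma 1,
$$
|u(t,x)|\le\sum_{m\ge0}(|t|/R)^m\le2\qquad\text{for }|t|\le R/2,\ x\in B(z,r/2).
$$

Therefore $v(s,\zeta)=u(Rs^2/2,\Phi(\zeta))$ satisfies the hypotheses of Lemma 2 with $M=2$. It follows that
$$
u\big(\tfrac R2\tanh^2\sigma,\,w\big)=g(w)+\tfrac R2\,\Delta g(w)\,\sigma^2+O(\sigma^4)
$$
is bounded by $2$ on the disc $|\sigma|<\beta(\zeta)$. Cauchy's estimate for the coefficient of $\sigma^2$ gives
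$$
|\Delta g(w)|\le\frac{4}{R\,\beta(\zeta)^2}.
$$
This is (4) with $q=2$.

### Proof for automorphisms

We construct a function that is bounded for all real times, so that the substitution $t=Rs^2/2$ becomes unnecessary.

If $R<256$, then (4) holds with a large absolute constant because $|\Delta g|\le2$. Assume $R\ge256$, and put
$$
N=\lfloor R/8\rfloor,\qquad L=N+\tfrac12.
$$
Then $L\ge R/16\ge16$. Define the entire functions
$$
\chi(t)=\frac{\sin t}{t}\,e^{-t^2/L},\qquad S(t)=\frac{\sin\pi t}{\pi t}\,\chi(t),
$$
and set
$$
u(t,x)=\sum_{j=-N}^{N}S(t-j)\,g(f^j(x)).
$$
We have $u(0,x)=g(x)$ and $u(1,x)=g(f(x))$. For real $t$ we have $|S(t)|\le\min\{1,1/(\pi t^2)\}$, and therefore
$$
|u(t,x)|\le2+\pi/3<4\qquad\text{for }t\in\mathbb R,\ x\in X. \tag{5}
$$
We claim that
$$
|u(t,x)|\le14\qquad\text{for }|t|\le L/8,\ x\in B(z,r/2). \tag{6}
$$

Fix such an $x$, and consider the Newton polynomial
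$$
h(s)=\sum_{m=0}^{2N}\binom{s+N}{m}\,\Delta^m(g\circ f^{-N})(x).
$$
Since $T=I+\Delta$, we have $h(j)=g(f^j(x))$ for integers $|j|\le N$. For $|s|\le3N$, the binomial coefficient has modulus at most $(4N)^m/m!$. Lemma 1, applied to $g\circ f^{-N}$, then gives
$$
|h(s)|\le\sum_{m\ge0}(4N/R)^m\le2\qquad\text{for }|s|\le3N.
$$

Let $Q$ be the square $|\operatorname{Re}s|,|\operatorname{Im}s|\le L$. It lies in $\{|s|\le3N\}$. For noninteger $t$ with $|t|\le L/8$, the residue theorem gives
$$
h(t)-u(t,x)=\frac1{2\pi i}\int_{\partial Q}\frac{h(s)}{s-t}\cdot\frac{\chi(t-s)\sin\pi t}{\sin\pi s}\,ds. \tag{7}
$$
For $s=\xi+iy\in\partial Q$ we have
$$
|\sin\pi s|\ge\tfrac14e^{\pi|y|},\qquad|\sin\pi t|\le e^{\pi|t|},\qquad\left|\frac{\sin(t-s)}{t-s}\right|\le e^{|t|+|y|}.
$$
Since $2|s|+|t|\le3L$ and $y^2/L\le|y|$, we also have
$$
\big|e^{-(t-s)^2/L}\big|\le\exp\big(|y|-\xi^2/L+3|t|\big).
$$
Thus the second factor in the integrand of (7) has modulus at most
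$$
4\exp\big((\pi+4)|t|-(\pi-2)|y|-\xi^2/L\big)\le4\exp\big(L-|y|-\xi^2/L\big)\le4.
$$
The last inequality holds because $|y|=L$ or $|\xi|=L$ on $\partial Q$.

The first factor has modulus at most $16/(7L)$, and $\partial Q$ has length $8L$. Hence $|h(t)-u(t,x)|\le256/(7\pi)<12$. This proves (6) for noninteger $t$, and by continuity for all $|t|\le L/8$.

By (5) and (6), Lemma 2 applies to $v(s,\zeta)=u(Ls/8,\Phi(\zeta))$ with $M=14$. So
$$
V(\sigma)=u\big(\tfrac L8\tanh\sigma,\,w\big)
$$
is bounded by $14$ on $|\sigma|<\beta(\zeta)$. Put $\sigma_1=\operatorname{artanh}(8/L)$, so that $\sigma_1\le16/L\le256/R$. If $\sigma_1<\beta(\zeta)$, the Schwarz lemma gives
$$
|\Delta g(w)|=|V(\sigma_1)-V(0)|\le\frac{28\,\sigma_1}{\beta(\zeta)}\le\frac{28\cdot256}{R\,\beta(\zeta)}.
$$
If $\sigma_1\ge\beta(\zeta)$, the same bound follows from $|\Delta g|\le2$. This is (4) with $q=1$. $\square$

Letting $\varepsilon\downarrow0$ shows that (4) also holds when (2) is satisfied with $\varepsilon=0$.

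### Proof of Theorem C

Use setting (K) with $r=1$ and $\rho=1/3$. Since $\operatorname{artanh}(1/3)<1/2$, every disc $\Phi$ with $\Phi(0)=z$ is allowed in Proposition 3. Moreover,
$$
(1-|\zeta|)^{-1}\le e^{2\operatorname{artanh}|\zeta|}.
$$
In (4), take the supremum over $g$ with $\|g\|\le1$ and $g(w)=0$. Then take the infimum over discs through $z$ and $w$. Optimality is shown in Section 6. $\square$

## 4. Estimates at the boundary

Let $\Lambda=\{\tau\in\mathbb C:|\tau-1|<1\}$. On $\Lambda$ we have $|\tau|^2<2\operatorname{Re}\tau$. Powers of $\tau$ are principal powers.

**Definition.** Let $\gamma>0$. A point $p\in\partial\Omega$ is *$\gamma$-accessible* if there are a holomorphic map $\varphi:\Lambda\to\Omega$ and constants $A,c>0$ such that
$$
|\varphi(\tau)-p|\le A|\tau|^\gamma,\qquad\delta(\varphi(\tau))\ge c\,|\tau|^{\gamma-1}\operatorname{Re}\tau\qquad(\tau\in\Lambda). \tag{8}
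$$

Fix such data and any $\eta\in(0,c/2]$. For $0<t<1$, put
$$
B_t=B(\varphi(t),\eta t^\gamma),\qquad E_f(t)=\sup_{x\in B_t}|f(x)-x|.
$$
For $x\in B_t$ we have
$$
\tfrac c2\,t^\gamma\le\delta(x)\le|x-p|\le(A+c)\,t^\gamma. \tag{9}
$$
So the balls $B_t$ approach $p$ nontangentially, at distance comparable to $t^\gamma$.

The next theorem is a quantitative form of Theorems A and B. It also shows that their hypotheses are needed only on a sequence of these balls.

**Theorem 4.** *Let $\Omega$ be bounded and let $p$ be $\gamma$-accessible. There are a nonempty open ball $U\subset\Omega$ and constants $C,t_0>0$ such that the following hold for every holomorphic $f:\Omega\to\Omega$.*

*(i) For $0<t<t_0$, we have $\ \sup_U|f-\mathrm{id}|\le C\,t^{-\gamma-2}E_f(t)$.*

*(ii) If $f$ is an automorphism and $0<t<t_0$, then $\ \sup_U|f-\mathrm{id}|\le C\,t^{-\gamma-1}E_f(t)$.*

*(iii) If $f\ne\mathrm{id}$ has a fixed point in $\Omega$, then $\ \liminf_{t\to0}\,t^{-\gamma-1}\log(1/t)\,E_f(t)>0$.*

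*Proof of (i) and (ii).* Let $U=B(\varphi(1),c/2)$. For $w\in U$, put
$$
\varphi_w(\tau)=\varphi(\tau)+\tau^{\gamma+1}\,(w-\varphi(1)).
$$
The added term has norm less than $c|\tau|^{\gamma-1}\operatorname{Re}\tau$. By (8), $\varphi_w$ maps $\Lambda$ into $\Omega$. Also $\varphi_w(1)=w$ and $|\varphi_w(\tau)-p|\le(A+c)|\tau|^\gamma$.

The Möbius map
$$
m_t(\zeta)=1-\frac{(1-t)-\zeta}{1-(1-t)\zeta}=\frac{t(1+\zeta)}{1-(1-t)\zeta}
$$
sends $\mathbb D$ onto $\Lambda$, with $m_t(0)=t$ and $m_t(1-t)=1$. Put $\Phi=\varphi_w\circ m_t$, so that $\Phi(1-t)=w$.

For $|\zeta|\le1/2$ we have $|m_t(\zeta)|\le3t$. Hence $|\Phi(\zeta)-p|\le A't^\gamma$ there, where $A'=3^\gamma(A+c)$. By the Schwarz lemma, for $|\zeta|\le 1/2$,
$$
|\Phi(\zeta)-\varphi(t)|\le|\Phi(\zeta)-\Phi(0)|+|\Phi(0)-\varphi(t)|\le4A't^\gamma|\zeta|+\tfrac c2\,t^{\gamma+1}.
$$
Choose $\rho=\min\{1/3,\eta/(16A')\}$ and $t_0=\eta/(2c)$. For $t<t_0$, the map $\Phi$ sends $\{|\zeta|\le\rho\}$ into $B(\varphi(t),\eta t^\gamma/2)$.

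Apply Proposition 3 in setting (E), with the ball $B_t$ and with $\zeta=1-t$. Use the functions $g(x)=\langle x-w,e\rangle/\operatorname{diam}\Omega$, where $e$ is any unit vector. We obtain
$$
|f(w)-w|\le C_0\operatorname{diam}\Omega\cdot\frac{E_f(t)}{\eta t^\gamma}\left(\frac{\log(1/\rho)}{t}\right)^q.
$$
This proves (i) and (ii).

*Proof of (iii).* Here constants may depend on $f$. Let $f(z_0)=z_0$. By (ii) and the identity theorem, we may assume that $f$ is not an automorphism.

The classical Cartan–Carathéodory theorem states that $|\det df_{z_0}|\le1$, with equality only for automorphisms. Hence $|\det df|\le\lambda$ on a small Kobayashi ball $W$ about $z_0$, for some $\lambda\in(0,1)$. Since $f(W)\subset W$, the functions $J_m=\det d(f^m)$ satisfy $|J_m|\le\lambda^m$ on $W$.

Cauchy's estimate gives $|J_m|\le(\operatorname{diam}\Omega/\delta)^n$ on $\Omega$, uniformly in $m$. Applying the three circles theorem along finite chains of balls, we see that $J_m\to0$ exponentially on every compact subset of $\Omega$.

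Put $H_m(\zeta)=J_m(\varphi(1-\zeta))$ for $\zeta\in\mathbb D$. By (8), $\delta(\varphi(1-\zeta))\ge\frac c2(1-|\zeta|)^{\gamma+1}$. Thus there are $a,C_1>0$ such that, for all $m$ and all $t<1/4$,
$$
\log|H_m|\le C_1-am\ \text{ on }|\zeta|=\tfrac12,\qquad\log|H_m|\le C_1\log(1/t)\ \text{ on }|\zeta|=1-\tfrac t2.
$$
Apply the three circles theorem at radius $1-t$. The inner circle has weight
$$
\frac{\log\big((1-t/2)/(1-t)\big)}{\log(2-t)}\ge\frac t2 ,
$$
and so
$$
\log|J_m(\varphi(t))|\le C_1\log(1/t)-amt/2. \tag{10}
$$

Now let $r=\eta t^\gamma$ and $m=\lfloor r/(4E_f(t))\rfloor$. Note that $E_f(t)>0$ because $f\neq\mathrm{id}$. Suppose $m\ge1$. The points $f^j(\varphi(t))$ with $0\le j\le m$ lie within $r/4$ of $\varphi(t)$. At each of them, Cauchy's estimate gives
$$
\|df-I\|\le2E_f(t)/r\le1/(2m).
$$
Therefore $|J_m(\varphi(t))|\ge(1-\frac1{2m})^{mn}\ge2^{-n}$.

Comparing with (10) yields $m\le C_2t^{-1}\log(1/t)$, and this also holds if $m=0$. Since $\eta t^\gamma/(4E_f(t))<m+1$, assertion (iii) follows. $\square$

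## 5. Proofs of the rigidity theorems

By (9), Theorem 4 and the identity theorem, nontangential contact $o(|z-p|^{1+2/\gamma})$ at a $\gamma$-accessible point forces $f=\mathrm{id}$. For automorphisms, $o(|z-p|^{1+1/\gamma})$ does. It remains to construct the discs $\varphi$.

### Proof of Theorem A

Choose $b\in(0,r_0)$ with $75\int_0^b\mu(x)\,dx/x\le1$. For $\operatorname{Re}s>0$, define the holomorphic function
$$
\psi(s)=s+75\int_0^b\frac{s}{x+s}\,\mu(x)\,dx.
$$
Since $|x+s|\ge x$, we have $|\psi(s)|\le2|s|$. Also
$$
\operatorname{Re}\frac{s}{x+s}=\frac{x\operatorname{Re}s+|s|^2}{|x+s|^2}
$$
is positive, and it is at least $1/25$ when $x\le4|s|$. For $|s|\le b/4$, keeping only the range $3|s|\le x\le4|s|$ in the integral gives
$$
\operatorname{Re}\psi(s)\ge\operatorname{Re}s+3|s|\,\mu(3|s|).
$$

For such $s$, every point $z$ of the ball $B(p+\psi(s)\nu,\operatorname{Re}s)$ satisfies
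$$
|z-p|<3|s|\qquad\text{and}\qquad\operatorname{Re}\langle z-p,\nu\rangle>3|s|\,\mu(3|s|).
$$
By (1), this ball lies in $\Omega$. Hence $\varphi(\tau)=p+\psi(b\tau/8)\nu$ satisfies (8) with $\gamma=1$.

For real $t\in(0,1)$, the number $\psi(bt/8)$ is real and at least $bt/8$. So $B_t\subset\Gamma_\theta$ if $\eta$ is small enough. Parts (a), (b) and (c) now follow from (9) and parts (i), (ii) and (iii) of Theorem 4. $\square$

### Proof of Theorem B

(a) Put $\gamma=2\theta/\pi\le1$ and $\varphi(\tau)=p+a\tau^\gamma\nu$, with $a=r_0/4$. The distance from $\varphi(\tau)$ to the complement of $\Gamma_\theta$ is
$$
a|\tau|^\gamma\sin\big(\gamma(\tfrac\pi2-|\arg\tau|)\big)\ge a\gamma\,|\tau|^{\gamma-1}\operatorname{Re}\tau,
$$
by concavity of the sine. Its distance to the sphere $|z-p|=r_0$ is at least $a|\tau|^\gamma$. So $p$ is $\gamma$-accessible.

(b) Put $\varphi(\tau)=(1-\tau/2)p$. In the given norm, the distance from $\varphi(\tau)$ to $\partial\Omega$ is
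$$
1-|1-\tau/2|\ge\tfrac12\big(\operatorname{Re}\tau-|\tau|^2/4\big)\ge\tfrac14\operatorname{Re}\tau .
$$
By equivalence of norms, $p$ is $1$-accessible. $\square$

### Proof of the Corollary

After a linear change of coordinates in the target, we may assume that $dF\to I$ in $\Gamma_\theta$.

Let $x\in\Gamma_{\theta/2}$ be close to $p$, and consider the closed ball about $x$ of radius $2|G(x)-F(x)|$. This ball lies in $\Gamma_\theta\cap\Omega$, and $\|dF-I\|\le1/2$ on it. So $y\mapsto y-F(y)+G(x)$ is a contraction of the ball into itself. Its fixed point is $F^{-1}(G(x))$, whence
$$
|F^{-1}(G(x))-x|\le2|G(x)-F(x)|.
$$
Now apply Theorem A to $F^{-1}\circ G$ in $\Gamma_{\theta/2}$. $\square$

## 6. Sharpness

The following examples are of a standard type. They use the self-maps $W\mapsto W+h(W)$ of the right half-plane with $h(W)=1/W$ or $h(W)=i$. The second is an automorphism.

**Theorem A.** Take the unit ball and $p=(1,0,\dots,0)$. The Cayley transform
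$$
(W,w')=\frac{(1+z_1,\,z')}{1-z_1}
$$
maps the ball onto $\{\operatorname{Re}W>|w'|^2\}$. The self-map $(W,w')\mapsto(W+h(W),w')$ corresponds to a map $f\ne\mathrm{id}$ with
$$
f(z)-z=-\frac{h(W)}{W+1+h(W)}\,(z-p).
$$
This is $O(|z-p|^3)$ for $h=1/W$, and $O(|z-p|^2)$ for $h=i$.

For $n\ge2$, the self-map $(z_1,z')\mapsto(z_1,z_1z')$ of the ball fixes $0$ and equals $z+O(|z-p|^2)$. So the power in (c) cannot be lowered.

Boundedness cannot simply be dropped, as the maps $(z_1,z_2+z_1^k)$ of $\{\operatorname{Re}z_1>0\}$ show. The Dini condition cannot be replaced by $C^1$ smoothness, by an example in [LQWZ].

**Theorem B(a).** Let $\gamma=2\theta/\pi$ and
$$
\Omega=\{\tau^\gamma:|\tau|<1,\ \operatorname{Re}\tau>0\}\times\mathbb D^{n-1}.
$$
This domain contains a truncated cone of half-angle $\theta$ at $p=0$. The function $W=1/\tau-\tau$ maps the half-disc conformally onto the right half-plane. In the coordinate $\tau$, the two maps above are $\tau+O(\tau^3)$ and $\tau+O(\tau^2)$. Acting on the first factor of $\Omega$, they give a self-map $z+O(|z|^{1+\pi/\theta})$ and an automorphism $z+O(|z|^{1+\pi/(2\theta)})$. Neither is the identity.

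**Theorem C.** In the right half-plane, take $w=1$ and $z=y$ with $y$ large, so that $e^{2\ell(z,w)}=y$. Each of the two maps moves $w$ by a fixed positive distance. Their displacements on the Kobayashi ball of radius $1$ about $z$ are $O(y^{-2})$ and $O(y^{-1})$ respectively. So the exponents $4$ and $2$ cannot be lowered.
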